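\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}

\let\Im\relax \DeclareMathOperator{\Im}{Im}
\let\Re\relax \DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{On the vertical distribution of Pollicott--Ruelle resonances for time changes of hyperbolic flows by closed one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guillop\'e and Zworski showed that a convex co-compact hyperbolic surface has $\Omega(T^{\kappa})$ resonances of height at most $T$ in a strip, for each $\kappa<1$. Jin--Zworski and Jin--Tao obtained the same exponents for the Pollicott--Ruelle resonances of Anosov and Axiom A flows. In these results the strip widens without bound as $\kappa\to1$. Suspension flows show that no general lower bound can be better than linear.

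We prove the linear bound, in a fixed strip, along an explicit one-parameter family through any hyperbolic flow with a homologically non-trivial closed orbit. If $X$ generates the flow and $\alpha$ is a closed integral one-form which detects such an orbit, then the bound holds for $X/(1+\varepsilon\alpha(X))$ for all $\varepsilon$ outside a set of Hausdorff dimension zero. In this generality the order of growth and the width of the strip are best possible, and the limiting density is best possible up to a factor of two. Similar bounds hold for the Ruelle zeta function and for twists by unitary characters. The argument does not decide whether a given value of $\varepsilon$ is exceptional.
\end{abstract}

\section{Introduction}

\subsection{Classical results for hyperbolic surfaces}

For a function $f$ meromorphic on $\C$, let $N(A,T;f)$ be the number of distinct zeros and poles of $f$ with $\Re s>-A$ and $0<\Im s<T$. Set
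$$
\underline D(A;f)=\liminf_{T\to\infty}\frac{N(A,T;f)}{T},\qquad
\overline D(A;f)=\limsup_{T\to\infty}\frac{N(A,T;f)}{T}.
$$

On a compact hyperbolic surface the zeros of the Selberg zeta function come from a self-adjoint operator, and Weyl's law counts them. On a convex co-compact surface of infinite area they are resonances, and lower bounds are much harder to obtain. Guillop\'e and Zworski \cite{GZ} proved that for each $\kappa<1$ there is a strip in which the number of resonances up to height $T$ is not $O(T^\kappa)$. The width of their strip is of order $1/(1-\kappa)$.

\subsection{Hyperbolic flows}

Let $X$ be a smooth vector field on a compact manifold $M$ which generates an Anosov flow or, more generally, an open hyperbolic system in the sense of section 2.1. For a closed orbit $\gamma$, possibly repeated, let $\ell(\gamma)$ be its period, $\ell^\sharp(\gamma)$ its primitive period, and $P_\gamma$ its linearized Poincar\'e map. The dynamical determinant and the Ruelle zeta function are defined for $\Re s\gg0$ by
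$$
d_X(s)=\exp\Big(-\sum_\gamma\frac{\ell^\sharp(\gamma)}{\ell(\gamma)}\,\frac{e^{-s\ell(\gamma)}}{|\det(I-P_\gamma)|}\Big),
\qquad
R_X(s)=\prod_{\gamma\ \mathrm{primitive}}\big(1-e^{-s\ell(\gamma)}\big).
$$
The function $d_X$ is entire, and its zeros are the Pollicott--Ruelle resonances of $X$; see \cite{GLP}, \cite{DZ} and \cite{DG16}.

Jin and Zworski \cite{JZ} (see also \cite{JT22}) proved the analogue of the Guillop\'e--Zworski bound for Anosov flows. Jin and Tao \cite{JT23} strengthened it to a lower bound $cT^{\kappa}$ and extended it to open hyperbolic systems and Axiom A flows. Again $\kappa<1$, and the strip depends on $\kappa$. To our knowledge these are the best published bounds for general flows. Much more is true for special classes, such as contact Anosov flows whose first band of resonances is isolated \cite{FT}. For constant-time suspensions, however, the growth is only linear; see Naud's appendix to \cite{JZ}. This leaves the problem of reaching the exponent $\kappa=1$ in a fixed strip without such special structure.

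\subsection{Time changes by closed one-forms}

Let $\alpha$ be a smooth closed real one-form on $M$ with integral periods, and put $n(\gamma)=\int_\gamma\alpha$. On the open interval $I=\{\varepsilon\in\R:\ 1+\varepsilon\alpha(X)>0\text{ on }M\}$ we consider
$$
X_\varepsilon=\frac{X}{1+\varepsilon\alpha(X)}.
$$
This flow has the same closed orbits and Poincar\'e maps as $X$, and its periods are $\ell(\gamma)+\varepsilon n(\gamma)$. If $X$ is the Reeb field of a contact form $\vartheta$, then $X_\varepsilon$ is the Reeb field of $\vartheta+\varepsilon\alpha$.

Let $u(\gamma)$ be the sum of $\log|z|$ over the eigenvalues $z$ of $P_\gamma$ with $|z|>1$. Two invariants enter our result:
\begin{equation}\label{invariants}
\chi(\varepsilon)=\sup_\gamma\frac{u(\gamma)}{\ell(\gamma)+\varepsilon n(\gamma)},
\qquad
\lambda(\varepsilon)=\inf_{n(\gamma)\neq0}\frac{\ell(\gamma)+\varepsilon n(\gamma)}{|n(\gamma)|}.
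\end{equation}
For $\theta\in\R/2\pi\Z$, let $d_{X,\theta}$ be obtained from $d_X$ by inserting the factor $e^{-i\theta n(\gamma)}$ in the sum. Its zeros are the resonances of $X$ on the corresponding flat unitary line bundle.

\subsection{The main result}

\begin{main}
Assume that $n(\gamma)\neq0$ for at least one closed orbit. There is a set $\mathcal E\subset I$ of Hausdorff dimension zero such that the following statements hold.

a) For every $\varepsilon\in I\setminus\mathcal E$,
$$
\underline D(A;d_{X_\varepsilon})>0\quad\text{for all }A>\chi(\varepsilon),
\qquad\text{and}\qquad
\lim_{A\to\infty}\underline D(A;d_{X_\varepsilon})\geq\frac{\lambda(\varepsilon)}{4\pi}.
$$

b) Assume also that $\det(I-P_\gamma)$ has the same sign for all $\gamma$, as is the case when the stable bundle is orientable. For every $\varepsilon\in I\setminus\mathcal E$,
$$
\underline D(A;R_{X_\varepsilon})>0\quad\text{for all }A>0,
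\qquad\text{and}\qquad
\lim_{A\to\infty}\underline D(A;R_{X_\varepsilon})\geq\frac{\lambda(\varepsilon)}{4\pi}.
$$

c) For every $\theta$ outside a subset of the circle of logarithmic capacity zero,
$$
\lim_{A\to\infty}\overline D(A;d_{X,\theta})\geq\frac{\lambda(0)}{4\pi}.
$$
\end{main}

The limits in $A$ exist in $[0,\infty]$ by monotonicity.

\subsection{Remarks concerning the Main Theorem}

Parts a) and b) give lower bounds at all large heights, and resonances are counted without multiplicity. No analyticity, pinching, invariant volume or Diophantine condition is assumed. In section 7 we show that the order $T$ and the thresholds $\chi(\varepsilon)$ and $0$ cannot be improved for the class of flows considered, and that $4\pi$ cannot be replaced by any number below $2\pi$.

The theorem falls short of a statement about every flow. The value $\varepsilon=0$ may belong to $\mathcal E$, and flows all of whose closed orbits vanish in real homology are not covered.

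\subsection{Further comments}

We do not use the local trace formula of \cite{JZ}. Instead we study a zeta function $Z(s,w)$ in which $w$ is dual to the integer $n(\gamma)$. The Fourier coefficients of $-\log Z$ in $w$ are Dirichlet series with positive coefficients. This forces the divisor of $Z$ to stay, on average, at bounded distance from $\Re w=0$. Up to a small error, that distance is superharmonic in $s$ except where the divisor meets the lines $w=\varepsilon s$, and Green's formula counts these intersections.

The ingredients have well-known sources. Dividing a Dirichlet series by its leading exponential and averaging the logarithm along vertical lines goes back to Littlewood and to Jessen and Tornehave \cite{JeT}. It was applied to derivatives of Selberg zeta functions in \cite{Luo} and \cite{JS}, and it is close to Herman's subharmonicity argument \cite{He}. The superharmonicity of the distance to a divisor is due to Hartogs, and its use to show that an analytic curve can omit only a polar set of values is classical. Potential theory in a parameter was used for generic lower bounds on resonances by Christiansen \cite{Ch}, and for expanding maps by Bandtlow and Naud \cite{BN}. We bound the exceptional set with Frostman measures, in the manner of Kaufman \cite{Ka}.

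\subsection{Outline of the paper}

Section 2 reduces the Main Theorem to a statement about Dirichlet series in two variables. Section 3 locates the divisor over a right half-plane, and section 4 contains two lemmas from potential theory. The proof is completed in section 5. Corollaries, examples and closing remarks occupy sections 6 to 8.

\section{Background material}

\subsection{Basic notation}

We write $s=\sigma+it$, and $\mathcal P_y(t)=y/(\pi(y^2+t^2))$ for the Poisson kernel.

Following \cite{DG16}, an \emph{open hyperbolic system} is a smooth non-vanishing vector field $X$ on a compact manifold $M$ with boundary, with two properties. First, if $\rho$ is a boundary defining function, then $X^2\rho<0$ wherever $\rho=X\rho=0$. Second, the set of points whose full orbit stays in $M$ is hyperbolic. Anosov flows are the case of empty boundary, and basic sets of Axiom A flows are brought into this form in \cite{DG18}. Both properties persist when $X$ is multiplied by a smooth positive function. As in \cite{DG16}, $P_\gamma$ is the differential of the flow at time $-\ell(\gamma)$ on the sum of the stable and unstable spaces.

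\subsection{Continuation in two variables}

We use the following result of Dyatlov and Guillarmou \cite[Theorem 4]{DG16}; for Anosov flows see \cite{DZ}.

\begin{theorem}\label{DG}
Let $\mathbf X$ be a first order operator on a vector bundle over $M$ with $\mathbf X(fv)=(Xf)v+f\mathbf Xv$, and let $\tau_\gamma$ be the map induced by $e^{-\ell(\gamma)\mathbf X}$ on the fiber over a point of $\gamma$. The series
$$
\sum_\gamma\frac{\ell^\sharp(\gamma)\,e^{-s\ell(\gamma)}\tr\tau_\gamma}{|\det(I-P_\gamma)|}
$$
converges absolutely for $\Re s\gg0$ and continues meromorphically to $\C$. Its poles are simple, they are the resonances of $\mathbf X$, and their residues are the multiplicities.
\end{theorem}

For $k\geq0$ define
$$
d_k(s,w)=\exp\Big(-\sum_\gamma\frac{\ell^\sharp(\gamma)}{\ell(\gamma)}\,
\frac{e^{-s\ell(\gamma)-wn(\gamma)}\tr\wedge^kP_\gamma}{|\det(I-P_\gamma)|}\Big).
$$

\begin{lemma}\label{entire}
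Each $d_k$ extends to an entire function on $\C^2$.
\end{lemma}

\begin{proof}
Fix $w$ and apply Theorem \ref{DG} to $\mathcal L_X+w\alpha(X)$ on the bundle of $k$-forms annihilated by contraction with $X$. The resulting series is $\partial_s\log d_k$, so $d_k(\cdot,w)$ is entire. On the other hand, for each $r$ the defining series shows that $d_k$ is jointly holomorphic for $|w|<r$ and $\Re s$ large. By Hartogs' lemma \cite[Lemma 2.2.11]{Ho}, it is jointly holomorphic on $\C\times\{|w|<r\}$.
\end{proof}

\subsection{Admissible zeta functions}

Consider a countable set of symbols $\gamma$, with numbers $\ell(\gamma)>0$, $n(\gamma)\in\Z$, $g(\gamma)>0$ and $u(\gamma)\geq0$. We call
\begin{equation}\label{Z}
Z(s,w)=\exp\Big(-\sum_\gamma g(\gamma)e^{-s\ell(\gamma)-wn(\gamma)}\Big)
\end{equation}
\emph{admissible} if the following conditions hold.

\begin{itemize}
\item[(A1)] $C_0=\sum_\gamma g(\gamma)e^{-h\ell(\gamma)}$ is finite for some $h\geq0$.
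\item[(A2)] $n\not\equiv0$, the number $\lambda=\inf\ell/|n|$ is positive, and $\chi=\sup u/\ell$ is finite.
\item[(A3)] Each $\gamma$ has iterates $\gamma^k$ with $\ell(\gamma^k)=k\ell(\gamma)$, $n(\gamma^k)=kn(\gamma)$, and $g(\gamma^k)\geq e^{-ku(\gamma)-o(k)}$ as $k\to\infty$.
\item[(A4)] $Z$ continues meromorphically to $\C^2$.
\end{itemize}

Let $J$ be the open interval of those $\varepsilon$ with $\inf(\ell+\varepsilon n)/\ell>0$. For $\varepsilon\in J$ the function $Z(s,w+\varepsilon s)$ is again admissible, with $\ell$ replaced by $\ell+\varepsilon n$ and with invariants $\lambda(\varepsilon)$ and $\chi(\varepsilon)$ given by \eqref{invariants}. These invariants are continuous on $J$, because $(\ell+\varepsilon'n)/(\ell+\varepsilon n)\to1$ uniformly as $\varepsilon'\to\varepsilon$. We will prove the following.

\begin{theorem}\label{abstract}
Let $Z$ be admissible, and put $Z_\varepsilon(s)=Z(s,\varepsilon s)$.

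a) For all $\varepsilon\in J$ outside a set of Hausdorff dimension zero, one has $\underline D(A;Z_\varepsilon)>0$ for every $A>\chi(\varepsilon)$, and $\lim_{A\to\infty}\underline D(A;Z_\varepsilon)\geq\lambda(\varepsilon)/4\pi$.

b) For all $\theta$ outside a set of capacity zero, $\lim_{A\to\infty}\overline D(A;Z(\cdot,i\theta))\geq\lambda/4\pi$.
\end{theorem}

\subsection{Frostman's theorems}

We say that a measure $\nu$ on $\R$ is \emph{$(K,\beta)$-Frostman} if every interval of length $r$ has measure at most $Kr^\beta$. A Borel set of positive Hausdorff dimension carries a compactly supported $(K,\beta)$-Frostman probability measure for some $K$ and some $\beta>0$; see \cite[Theorem 8.8]{Ma}. A Borel subset of the circle with positive capacity carries a probability measure $\nu$ for which
\begin{equation}\label{W}
W(\nu)=\sup_{v\in\R}\int-\log\Big|\sin\frac{v-x}{2}\Big|\,d\nu(x)
\end{equation}
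is finite, namely the equilibrium measure of a non-polar compact subset \cite[Theorem 3.3.4]{Ra}. Measures of either kind have no atoms.

\section{The divisor over the half-plane $\Re s>h$}

From now on $Z$ is admissible. Its zero set and polar set are analytic curves in $\C^2$, and they meet in the discrete set of indeterminacy points. Let $V$ be the union of their irreducible components, omitting those of the form $\{s_0\}\times\C$. The set $V$ is invariant under $w\mapsto w+2\pi i$ and under complex conjugation. Define
$$
b(s)=\inf\{|\Re w|:\ (s,w)\in V\}\in[0,\infty].
$$
This function is lower semicontinuous, and $b(\bar s)=b(s)$.

\begin{proposition}\label{right}
For $\sigma>h$ one has $b(\sigma+it)\geq\lambda(\sigma-h)$, and for every $y>0$
\begin{equation}\label{meanb}
\int_0^\infty\big(b(\sigma+it)-\lambda(\sigma-h)\big)\,2\mathcal P_y(t)\,dt\leq\lambda(\chi+h).
\end{equation}
\end{proposition}

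\begin{proof}
Since $|n|\leq\ell/\lambda$, the series in \eqref{Z} converges absolutely when $|\Re w|<\lambda(\sigma-h)$. This proves the first assertion. It also shows that none of the omitted components lies over $\Re s>h$.

Fix $s$ with $\sigma>h$. Then $Z(s,\cdot)$ is holomorphic and non-zero in the strip $|\Re w|<b(s)$. Near $\Re w=0$ we have
$$
-\log Z(s,w)=\sum_{m\in\Z}a_m(s)e^{-mw},\qquad a_m(s)=\sum_{n(\gamma)=m}g(\gamma)e^{-s\ell(\gamma)}.
$$
The logarithm continues to the whole strip and remains periodic. Cauchy's estimates therefore give
\begin{equation}\label{cauchy}
\limsup_{|m|\to\infty}\frac{\log|a_m(s)|}{|m|}\leq-b(s).
\end{equation}

By taking high iterates of symbols for which $\ell/|n|$ is close to $\lambda$, we find a sequence $\gamma_j$ such that, with $m_j=n(\gamma_j)$,
$$
|m_j|\to\infty,\qquad\frac{\ell(\gamma_j)}{|m_j|}\to\lambda,\qquad
\liminf_{j\to\infty}\frac{\log g(\gamma_j)}{|m_j|}\geq-\lambda\chi.
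$$
Put $f_j(s)=C_0^{-1}e^{\lambda|m_j|(s-h)}a_{m_j}(s)$. Every term of $a_{m_j}$ has $\ell(\gamma)\geq\lambda|m_j|$, so $|f_j|\leq1$ for $\Re s\geq h$. At the real point $\sigma+y$ all terms are positive. Keeping only the term $\gamma_j$, we obtain
$$
\limsup_{j\to\infty}\frac{-\log f_j(\sigma+y)}{|m_j|}\leq\lambda(\chi+h).
$$
The Poisson--Jensen inequality for the bounded function $f_j$ in the half-plane $\Re s>\sigma$ reads
$$
\int_\R-\log|f_j(\sigma+it)|\,\mathcal P_y(t)\,dt\leq-\log f_j(\sigma+y).
$$
The integrand is non-negative, and by \eqref{cauchy}
$$
\liminf_{j\to\infty}\frac{-\log|f_j(\sigma+it)|}{|m_j|}\geq b(\sigma+it)-\lambda(\sigma-h).
$$
Fatou's lemma and the symmetry of $b$ now give \eqref{meanb}.
\end{proof}

\section{Preliminary lemmas}

We treat the two families of lines $w=xL(s)$, $x\in\R$, together: $L(s)=s$ for time changes, and $L(s)=i$ for characters. Put
$$
S_x=\{s:\ (s,xL(s))\in V\},\qquad
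N_x(A,T)=\#\{s\in S_x:\ \sigma>-A,\ 0<t<T\}.
$$
The number of points of $S_x$ in an open set is a Borel function of $x$, since the set where it is at least $k$ is $\sigma$-compact.

When $L(s)=s$ we only consider $|x|<\lambda$. In both cases the line then enters the region where \eqref{Z} converges, so $Z$ restricts to a non-zero meromorphic function on it. Only countably many of the lines contain an indeterminacy point with $t>0$. Hence
\begin{equation}\label{compare}
N\big(A,T;Z(s,xL(s))\big)\geq N_x(A,T)\quad\text{for all $A$ and $T$,}
\end{equation}
except for countably many $x$.

For a compactly supported probability measure $\nu$ on $\R$ without atoms, define
$$
p(s,w)=2\int\log\Big|2\sinh\frac{w-xL(s)}{2}\Big|\,d\nu(x),
\qquad
e(s)=\sup_{w\in\C}\big|p(s,w)-|\Re w|\big|.
$$
The first lemma compares $p$ with $|\Re w|$.

\begin{lemma}\label{error}
a) If $L(s)=i$, then $e(s)\leq2W(\nu)$.

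b) Let $L(s)=s$, and let $\nu$ be $(K,\beta)$-Frostman with support in $[-\tau,\tau]$. Then $e$ is locally bounded in $t>0$, and $e(s)\leq\tau|\sigma|+F(s)$, where $F\geq0$ satisfies
$$
\frac1T\int_0^TF(\sigma+it)\,dt\leq C_\beta\,(KT^{-\beta})^{1/2}
\quad\text{for all $\sigma\in\R$ and $T>0$.}
$$
\end{lemma}

\begin{proof}
For real $a$ and $v$,
\begin{equation}\label{sinh}
2\log\Big|2\sinh\frac{a+iv}{2}\Big|=|a|+2\log\big|1-e^{-|a|+iv}\big|.
\end{equation}
Moreover,
\begin{equation}\label{sine}
|\sin(v/2)|\leq|1-re^{iv}|\leq2\quad\text{for }0\leq r\leq1.
\end{equation}
Averaging \eqref{W} over $v$ shows that $W(\nu)\geq\log2$, and part a) follows.

For part b), take $a=\Re w-x\sigma$ and $v=\Im w-xt$. The $\nu$-integral of $|a|$ differs from $|\Re w|$ by at most $\tau|\sigma|$. By the Frostman condition, $\int\log|\sin(v/2)|\,d\nu(x)$ is bounded uniformly for $w\in\C$ and $t$ in a compact subset of $(0,\infty)$. Thus $e$ is locally bounded.

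To estimate the last term of \eqref{sinh}, we use, for $0<r<1$,
$$
\log\big|1-re^{-|a|+iv}\big|=-\Re\sum_{k\geq1}\frac{r^k}{k}e^{-k|a|+ikv},
\qquad
e^{-k|a|}=\int_\R e^{ikay}\mathcal P_1(y)\,dy.
$$
Integrate against $\nu$ and let $r\to1$, which is justified by \eqref{sine} and dominated convergence. The $\nu$-integral of the last term of \eqref{sinh} is then bounded in absolute value by
$$
F(s)=2\sum_{k\geq1}\frac1k\int_\R\big|\widehat\nu\big(k(t+\sigma y)\big)\big|\,\mathcal P_1(y)\,dy,
\qquad\widehat\nu(\xi)=\int e^{-ix\xi}d\nu(x).
$$
For every $\xi_0\in\R$ and $Y>0$,
$$
\int_\R|\widehat\nu(\xi)|^2e^{-(\xi-\xi_0)^2/Y^2}d\xi
\leq\sqrt\pi\,Y\iint e^{-Y^2(x-x')^2/4}\,d\nu(x)\,d\nu(x')\leq CKY^{1-\beta}.
$$
By the Cauchy--Schwarz inequality, the mean of $|\widehat\nu|$ over any interval of length $kT$ is at most $C(K(kT)^{-\beta})^{1/2}$. Since $\sum k^{-1-\beta/2}$ converges, the bound for $F$ follows.
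\end{proof}

\begin{lemma}\label{laplace}
Let $G$ be a bounded open subset of $\{t>0\}$ on which $e$ is locally bounded. Assume that the measure
$$
\mu=\int\sum_{s\in S_x\cap G}\delta_s\;d\nu(x)
$$
is finite. For $B>0$ put
$$
q(s)=\min\Big(B,\ \inf_{w:\,(s,w)\in V}p(s,w)\Big).
$$
Then $|q-\min(b,B)|\leq e$, and $\Delta q\leq4\pi\mu$ in $G$ in the sense of distributions.
\end{lemma}

\begin{proof}
The first assertion follows from the definition of $e$, and it shows that $q$ is locally bounded. Let $U(s)=2\int\log|s-z|\,d\mu(z)$, so that $\Delta U=4\pi\mu$. We must show that $\Delta(U-q)\geq0$.

Fix $s_0\in G$, and let $e\leq C$ near $s_0$. Only points of $V$ with $|\Re w|\leq B+C$ can affect $q$ there. Since $V$ has no component $\{s_0\}\times\C$, it has finitely many such points over $s_0$ modulo $2\pi i$. Apply the Weierstrass preparation theorem at each of them. We obtain a punctured disc about $s_0$, each point of which has a neighborhood where
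$$
q=\min(B,p_1,\dots,p_m),\qquad p_j(s)=p(s,w_j(s)).
$$
Here the $w_j$ are holomorphic functions whose graphs lie in $V$, and $m=0$ is allowed.

The function $\sinh\big((w_j(s)-xL(s))/2\big)$ vanishes exactly where one of the holomorphic functions $(w_j(s)-2\pi ik)/L(s)$, $k\in\Z$, takes the value $x$. Together these functions have countably many critical values. Hence for $\nu$-almost every $x$ the zeros are isolated and simple. They belong to $S_x$, by the periodicity of $V$. The integrand defining $p_j$ is locally bounded above and $p_j$ is locally bounded, so Fubini's theorem applies and gives $\Delta p_j\leq4\pi\mu$.

Thus $U-B$ and all the $U-p_j$ agree almost everywhere with subharmonic functions. So does their maximum $U-q$, throughout the punctured disc. Finally, $U-q$ is bounded above near $s_0$, so the singularity at $s_0$ is removable \cite[Theorem 3.6.1]{Ra}.
\end{proof}

\section{Vertical distribution of zeros}

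\subsection{A lower bound on average}

Fix a smooth probability density $\phi$ with compact support in $(0,1)$, and numbers $\Lambda\geq1$ and $y>0$ with $\phi\leq2\Lambda\mathcal P_y$. For $A>0$ and $\kappa\geq0$ put
\begin{equation}\label{constant}
c(A,\kappa)=\frac{\lambda\big(A+h-\Lambda(\chi+h)\big)-2\kappa}{4\pi\|\phi\|_\infty\,(A+h+1)}.
\end{equation}
Two choices of $\phi$ will be used.

\begin{itemize}
\item[(i)] Since $\int_0^12\mathcal P_y\to1$ as $y\to0$, a suitable $\phi$ exists for every $\Lambda>1$. Hence for each $A>\chi$ we can arrange that $c(A,0)>0$.
\item[(ii)] We may take $\|\phi\|_\infty$ arbitrarily close to $1$, with $y=1$ and $\Lambda=2\pi$. Hence, given $\kappa\geq0$ and $c<\lambda/4\pi$, we can arrange that $c(A,\kappa)>c$ for all large $A$.
\end{itemize}

\begin{proposition}\label{average}
Let $0<c<c(A,\kappa)$. There are $\sigma^*>h$, $\delta>0$ and $T_0$, independent of $\nu$, with the following property. Let $T\geq T_0$ and $G=\{-A<\sigma<\sigma^*,\ 0<t<T\}$. Assume that $e$ is locally bounded on $G$ and that $e\leq\kappa+F$ there, where $F\geq0$ and $\int_0^TF(\sigma+it)\,dt\leq\delta T$ for each $\sigma$. Then
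$$
\int N_x(A,T)\,d\nu(x)\geq cT.
$$
\end{proposition}

\begin{proof}
Choose $A'\in(0,A)$ with $c<c(A',\kappa)$. Put $\sigma_0=-A'$ and $\sigma_1=h+1$, and let $\sigma_2>\sigma_1+1$ be a large number to be fixed below. Set
$$
D_0=\sigma_1-\sigma_0,\qquad D_2=\sigma_2-\sigma_1,\qquad\sigma^*=\sigma_2+1,\qquad B=\lambda\sigma^*.
$$
Take the piecewise linear function which vanishes outside $[\sigma_0,\sigma_2]$ and has its peak, of height $1$, at $\sigma_1$. Let $k$ be its convolution with an even smooth probability density $\varrho$ compactly supported in $|\sigma|<\min(1/2,A-A')$. Then $0\leq k\leq1$ and
$$
k''(\sigma)=\frac{\varrho(\sigma-\sigma_0)}{D_0}-\Big(\frac1{D_0}+\frac1{D_2}\Big)\varrho(\sigma-\sigma_1)+\frac{\varrho(\sigma-\sigma_2)}{D_2}.
$$
With $\phi_T(t)=\phi(t/T)/T$, the function $k(\sigma)\phi_T(t)$ is non-negative and compactly supported in $G$.

We may assume that $\int N_x(A,T)\,d\nu$ is finite. It bounds the mass of the measure $\mu$ in Lemma \ref{laplace}. Writing $b_B=\min(b,B)$, we deduce from that lemma that
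\begin{align}\label{green}
\frac{4\pi\|\phi\|_\infty}{T}\int N_x(A,T)\,d\nu(x)
&\geq\iint b_B\,k''\phi_T+\iint(q-b_B)\,k''\phi_T+\iint q\,k\,\phi_T''\notag\\
&=I_1+I_2+I_3.
\end{align}

We begin with $I_1$. Let $Q(\sigma)=\int b_B(\sigma+it)\phi_T(t)\,dt$. Near $\sigma_0$ we use only $Q\geq0$. Near $\sigma_2$, Proposition \ref{right} and the choice of $B$ give $Q(\sigma)\geq\lambda(\sigma-h)$. Since $\phi_T\leq2\Lambda\mathcal P_{yT}$, inequality \eqref{meanb} gives
$$
Q(\sigma)\leq\lambda(\sigma-h)+\Lambda\lambda(\chi+h)
$$
near $\sigma_1$. These bounds are affine in $\sigma$ and $\varrho$ is even, so
$$
I_1\geq\frac{\lambda(\sigma_2-h)}{D_2}-\lambda\big(1+\Lambda(\chi+h)\big)\Big(\frac1{D_0}+\frac1{D_2}\Big).
$$

Next, the inequality $|q-b_B|\leq\kappa+F$ gives
$$
|I_2|\leq2\Big(\frac1{D_0}+\frac1{D_2}\Big)\big(\kappa+\delta\|\phi\|_\infty\big).
$$
Since $|q|\leq B+\kappa+F$ and $\phi_T''=O(T^{-3})$, we also have $I_3=O(T^{-2})$, with a constant independent of $\nu$.

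As $\sigma_2\to\infty$ and $\delta\to0$, our lower bound for $I_1+I_2$ tends to
$$
\lambda-\frac{\lambda\big(1+\Lambda(\chi+h)\big)+2\kappa}{A'+h+1}=4\pi\|\phi\|_\infty\,c(A',\kappa).
$$
This exceeds $4\pi\|\phi\|_\infty c$. We fix $\sigma_2$ and $\delta$ accordingly, and then $T_0$. The proposition follows from \eqref{green}.
\end{proof}

\subsection{Time changes}

\begin{proposition}\label{local}
Let $0<c<c(A,0)$. There is $\tau>0$ such that $\underline D(A;Z_x)\geq c$ for all $x\in[-\tau,\tau]$ outside a set of Hausdorff dimension zero.
\end{proposition}

\begin{proof}
Take $L(s)=s$. Choose $\kappa>0$ with $c<c(A,\kappa)$, and let $\sigma^*$, $\delta$ and $T_0$ be as in Proposition \ref{average}. Choose $\tau\in(0,\lambda)$ with $\tau\max(A,\sigma^*)\leq\kappa$. Put
$$
E_T=\{x\in[-\tau,\tau]:\ N_x(A,T)<cT\}.
$$

Let $\nu_0$ be a $(K,\beta)$-Frostman probability measure, let $T\geq T_0$, and suppose that $m=\nu_0(E_T)$ is positive. The probability measure $\nu=m^{-1}\nu_0|_{E_T}$ is $(K/m,\beta)$-Frostman, and it violates the conclusion of Proposition \ref{average}. By Lemma \ref{error}b), this is possible only if $C_\beta(KT^{-\beta}/m)^{1/2}>\delta$. Therefore
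\begin{equation}\label{bad}
\nu_0(E_T)\leq C_\beta^2\,\delta^{-2}KT^{-\beta}.
\end{equation}

Let $T_j=e^{\sqrt j}$, and let $E$ be the Borel set of those $x$ which lie in infinitely many $E_{T_j}$. By \eqref{bad} and the Borel--Cantelli lemma, $E$ is null for every Frostman probability measure. Hence $E$ has Hausdorff dimension zero.

Now let $x\in[-\tau,\tau]\setminus E$. Since $N_x(A,T)$ is non-decreasing in $T$ and $T_{j+1}/T_j\to1$, we have $\liminf N_x(A,T)/T\geq c$. We conclude by \eqref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}a)]
Fix an integer $m\geq1$ and a point $\varepsilon_0\in J$. Apply Proposition \ref{local} to the admissible function $Z(s,w+\varepsilon_0s)$, once with choice (i) and once with choice (ii). We obtain an open interval about $\varepsilon_0$ on which, outside a set of dimension zero,
$$
\underline D\big(\chi(\varepsilon_0)+1/m;Z_\varepsilon\big)>0
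\qquad\text{and}\qquad
\lim_{A\to\infty}\underline D(A;Z_\varepsilon)\geq\frac{\lambda(\varepsilon_0)}{4\pi}-\frac1m.
$$
Shrink the interval so that $\chi(\varepsilon)$ and $\lambda(\varepsilon)$ vary by less than $1/m$ on it. The same inequalities then hold with $\varepsilon$ in place of $\varepsilon_0$ and $2/m$ in place of $1/m$.

For each $m$, countably many such intervals cover $J$. The union of the exceptional sets over these intervals and over all $m$ still has dimension zero, and the assertion holds outside it.
\end{proof}

\subsection{Characters}

\begin{proof}[Proof of Theorem \ref{abstract}b)]
Take $L(s)=i$ and fix $c\in(0,\lambda/4\pi)$. Let $E$ be the Borel set of those $x\in[0,2\pi)$ for which $\limsup N_x(A,T)/T<c$ for every $A$. By \eqref{compare}, and because a countable union of Borel sets of capacity zero has capacity zero, it is enough to prove that $E$ has capacity zero.

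If it does not, then $E$ carries a probability measure $\nu_0$ with $W(\nu_0)<\infty$. Put $\kappa=4W(\nu_0)$, and use choice (ii) to find $A$ with $c<c(A,\kappa)$. For large $T$ the set $\{x:\ N_x(A,T)<cT\}$ has $\nu_0$-measure at least $1/2$. The normalized restriction $\nu$ of $\nu_0$ to this set satisfies $W(\nu)\leq2W(\nu_0)$, so $e\leq\kappa$ by Lemma \ref{error}a). Proposition \ref{average}, with $F=0$, now gives $\int N_x(A,T)\,d\nu\geq cT$. This contradicts the choice of $\nu$.
\end{proof}

\subsection{Proof of the Main Theorem}

The function $d_0(s,w)$ has the form \eqref{Z} with
$$
g(\gamma)=\frac{\ell^\sharp(\gamma)}{\ell(\gamma)\,|\det(I-P_\gamma)|}.
$$
Condition (A1) is part of Theorem \ref{DG}. Condition (A2) holds because $\alpha(X)$ is bounded and the differential of the flow grows at most exponentially. Since $P_\gamma$ has no eigenvalue on the unit circle, $|\det(I-P_\gamma^k)|=e^{ku(\gamma)}(1+o(1))$, which gives (A3). Condition (A4) is Lemma \ref{entire}. Moreover $I\subset J$, and
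$$
d_{X_\varepsilon}(s)=d_0(s,\varepsilon s),\qquad d_{X,\theta}(s)=d_0(s,i\theta).
$$
Parts a) and c) thus follow from Theorem \ref{abstract}.

For part b), take $g=\ell^\sharp/\ell$ and $u=0$, so that $Z_\varepsilon=R_{X_\varepsilon}$ and the threshold $\chi(\varepsilon)$ in Theorem \ref{abstract} vanishes. Conditions (A1)--(A3) hold as before. By the sign assumption and the identity $\sum_k(-1)^k\tr\wedge^kP=\det(I-P)$, either $Z$ or $1/Z$ equals $\prod_kd_k^{(-1)^k}$. Lemma \ref{entire} gives (A4), and Theorem \ref{abstract} applies. We let $\mathcal E$ be the union of the two exceptional sets. \qed

\section{Corollaries of the Main Theorem}

Let $\mathcal U\subset H^1(M,\R)$ be the open set of classes which have a closed representative $\omega$ with $1+\omega(X)>0$. Put $X^\omega=X/(1+\omega(X))$. The periods of $X^\omega$, and hence its resonances, depend only on the class of $\omega$. So does
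$$
\chi_\omega=\sup_\gamma\frac{u(\gamma)}{\ell(\gamma)+\int_\gamma\omega}.
$$

\begin{corollary}\label{classes}
Assume that some closed orbit is non-zero in $H_1(M,\R)$. Then for Lebesgue almost every class $[\omega]\in\mathcal U$ one has $\underline D(A;d_{X^\omega})>0$ for all $A>\chi_\omega$.
\end{corollary}

\begin{proof}
The proof of Lemma \ref{entire} works with several forms at once, so $d_{X^\omega}$ depends continuously on $[\omega]$. By Hurwitz's theorem, $N(A,T;d_{X^\omega})$ is lower semicontinuous in $[\omega]$. Since $\chi_\omega$ is continuous, the set where the assertion fails is Borel.

Choose an integral form $\alpha$ with non-zero integral over some closed orbit. We have $(X^\omega)_\varepsilon=X^{\omega+\varepsilon\alpha}$. By the Main Theorem, the exceptional set meets every line parallel to $[\alpha]$ in a null set. Fubini's theorem completes the proof.
\end{proof}

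For example, let $\Sigma$ be a closed negatively curved manifold with $b_1(\Sigma)>0$, and let $\omega$ be a closed one-form on $\Sigma$ with $|\omega|<1$. The geodesic flow of the Randers metric $|v|+\omega(v)$ is conjugate to the time change of the Riemannian geodesic flow by the pull-back of $\omega$. Applying the argument above to classes on $\Sigma$ gives a linear lower bound for almost every such class, in every dimension and without pinching.

\begin{corollary}
Let $\Gamma\backslash\mathbb H$ be a non-elementary convex co-compact hyperbolic surface of infinite area, and let $n:\Gamma\to\Z$ be a non-zero homomorphism. For every $\theta$ outside a set of capacity zero there is an $A$ such that the twisted Selberg zeta function
$$
Z_{\Gamma,\theta}(s)=\prod_{\gamma\ \mathrm{primitive}}\ \prod_{k\geq0}\big(1-e^{-i\theta n(\gamma)}e^{-(s+k)\ell(\gamma)}\big)
$$
satisfies $\overline D(A;Z_{\Gamma,\theta})>0$.
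\end{corollary}

\begin{proof}
With $w$ in place of $i\theta$, the product is the Fredholm determinant of a transfer operator and is entire in $(s,w)$; see \cite{JNS}. It has the form \eqref{Z} with $g=\ell^\sharp/(\ell(1-e^{-\ell}))$, and we may take $u=0$. Geodesic length is comparable to cyclically reduced word length, which gives (A1) and (A2). Theorem \ref{abstract}b) applies.
\end{proof}

\section{Examples}

\subsection{Suspensions}

Let $X$ be the suspension, with return time $1$, of a hyperbolic automorphism $f$ of a torus, and let $\alpha$ be the differential of the time coordinate. The map $f^m$ has $|\det(I-f^{-m})|$ fixed points, so
$$
d_{X_\varepsilon}(s)=1-e^{-(1+\varepsilon)s},\qquad\lambda(\varepsilon)=1+\varepsilon.
$$
Hence $N(A,T;d_{X_\varepsilon})\sim\lambda(\varepsilon)T/2\pi$ for every $A>0$ and every $\varepsilon\in I$. The order $T$ in the Main Theorem is therefore optimal, and the constant $\lambda(\varepsilon)/4\pi$ is within a factor of two of the best possible one.

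\subsection{A single closed orbit}

Consider a three-dimensional open system whose trapped set is one closed orbit of period $\ell$, with $n=1$ and with Poincar\'e eigenvalues $e^{\pm u}$. Then
$$
d_{X_\varepsilon}(s)=\prod_{j\geq1}\big(1-e^{-ju-(\ell+\varepsilon)s}\big)^j,
\qquad
R_{X_\varepsilon}(s)=1-e^{-(\ell+\varepsilon)s},
$$
and $\chi(\varepsilon)=u/(\ell+\varepsilon)$. The first function has no zeros in $\Re s>-\chi(\varepsilon)$, and the second has no zeros or poles in $\Re s>0$. Thus the conditions $A>\chi(\varepsilon)$ in part a) and $A>0$ in part b) cannot be relaxed.

\section{Concluding remarks}

Theorem \ref{abstract} assumes no bound on the growth of $Z$. The reason is that in Proposition \ref{right} the index $m_j$ tends to infinity while the height stays fixed. In the trace formula method, by contrast, the orbits used have length comparable to $\log T$, and balancing their contribution against the error term is what costs a power of $T$.

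The integrality of $n(\gamma)$ is essential to our argument, since it makes $Z$ periodic in $w$. The method therefore does not apply to arbitrary families of time changes. It also follows only the branch of the divisor nearest to $\Re w=0$. A superlinear bound, such as the fractal Weyl law predicts for convex co-compact surfaces, would require control of many branches at once.

\end{document}
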